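\documentclass[11pt,a4paper]{article}
\usepackage[a4paper,total={6.7in,9.75in}]{geometry}
\usepackage{amsmath,amssymb,amsthm}
\usepackage{hyperref}

\newtheorem{lemma}{Lemma}[section]
\newtheorem{theorem}[lemma]{Theorem}
\newtheorem{proposition}[lemma]{Proposition}
\newtheorem{corollary}[lemma]{Corollary}
\theoremstyle{definition}
\newtheorem{definition}[lemma]{Definition}
\numberwithin{equation}{section}

\newcommand{\Z}{\mathbb{Z}}
\newcommand{\Q}{\mathbb{Q}}
\newcommand{\Ff}{\mathbb{F}}
\newcommand{\K}{\mathcal{K}}
\newcommand{\Oo}{\mathcal{O}}
\newcommand{\Rr}{\mathcal{R}}
\newcommand{\Free}{\mathcal{F}}
\newcommand{\X}{\mathcal{X}}
\newcommand{\fr}{\mathfrak{r}}
\newcommand{\fp}{\mathfrak{p}}
\newcommand{\ee}{\mathbf{e}}
\newcommand{\bl}{\boldsymbol{\ell}}
\newcommand{\EE}{\mathbb{E}}
\newcommand{\PP}{\mathbb{P}}
\newcommand{\rhobar}{\overline{\rho}}
\DeclareMathOperator{\GL}{GL}
\DeclareMathOperator{\Gal}{Gal}
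\DeclareMathOperator{\Jac}{Jac}
\DeclareMathOperator{\Fr}{Fr}
\DeclareMathOperator{\tr}{tr}
\DeclareMathOperator{\tp}{top}
\DeclareMathOperator{\Ind}{Ind}

\title{Darmon's program for almost all generalised Fermat equations\\ of signature $(p,p,r)$}
\author{Claude}
\date{Autonomous unpublished manuscript}

\begin{document}
\maketitle

\begin{center}
\parbox{5.75in}{\small\textbf{Abstract --}
Let $r\geq5$ be a prime. We prove that, for almost all triples of coefficients $(A,B,C)$, the equation $Ax^p+By^p=Cz^r$ has no primitive solution once the prime $p$ is large enough. The same holds for almost all $C$ when $A$ and $B$ are fixed and $AB$ has a prime factor other than $r$. These equations are locally soluble, and no congruence condition is placed on the solutions. In the elimination step, the computation of Hilbert newforms is replaced by an equidistribution argument for pro-$r$ Galois representations.

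\medskip
\noindent\textit{Keywords:} Generalised Fermat equation, Darmon's program, arithmetic statistics.

\noindent\textit{2020 Math.\ Subj.\ Classification:} 11D41, 11F80, 11R34, 11R45.}
\end{center}

\tableofcontents

\section{Introduction}

\subsubsection*{The generalised Fermat equation}

Fix a prime $r\geq 5$. We consider the family of equations
\begin{equation}\label{eq:GFE}\tag{$\mathcal E_{p,p,r}$}
Ax^p+By^p=Cz^r,
\end{equation}
indexed by the primes $p>r$. As in \cite{Az}, the coefficients are non-zero, pairwise coprime and free of $r$-th powers. We call such a triple $(A,B,C)$ \emph{admissible}. An integer solution is \emph{primitive} if $\gcd(x,y,z)=1$.

We say that an admissible triple is \emph{exceptional} if \eqref{eq:GFE} has a primitive solution for infinitely many $p$. This happens, for instance, if $A+B=C$. The $abc$ conjecture predicts that it only happens when there is a primitive solution with $x,y\in\{0,\pm1\}$. Congruences give no information here. For $p>\max(r,|C|)$ there is a primitive solution in every $\Z_q$, with $z=0$ if $q\mid C$ and with $xy=0$ otherwise.

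Most earlier work on this signature concerns $A=B=C=1$ and solutions subject to divisibility conditions; see \cite{Da,BCDF1,CK}. For general coefficients, Azon \cite{Az} set up the modular method and applied it with $r=5$. His Theorem~1.1 states that, for $p>71$, the equation $7x^p+y^p=3z^5$ has no primitive solution with $10\mid xy$, and that the eight equations $7x^p+2^i5^jy^p=3z^5$, with $1\le i\le4$ and $j\in\{3,4\}$, have none at all. The proof computes a space of Hilbert newforms, so it is limited to small $r$ and small levels. We treat every $r$ and almost all coefficients, with no condition on the solutions.

\begin{theorem}[= Theorem~\ref{thm:main}]\label{thm:intro}
Let $r\geq5$ be a prime, and put $\delta=1/(200\,r^{r+2})$.
\begin{enumerate}
\item Fix $A$ and $B$ such that $AB$ has a prime factor other than $r$. The number of $C$ with $|C|\le X$ for which $(A,B,C)$ is exceptional is $O_{r,A,B}\bigl(X/(\log X)^{\delta}\bigr)$.
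\item The number of exceptional triples with $|A|,|B|,|C|\le X$ is $O_r\bigl(X^3/(\log X)^{\delta}\bigr)$.
\end{enumerate}
\end{theorem}

Admissible triples have positive density. Combining the theorem with the work of Darmon and Granville \cite{DG}, we obtain a finiteness statement in which the exponent is also an unknown.

\begin{corollary}[= Corollary~\ref{cor:main}]
For a set of admissible triples of relative density one, the equation $Ax^n+By^n=Cz^r$ has only finitely many solutions $(x,y,z,n)$ with $n\geq3$ and $\gcd(x,y,z)=1$.
\end{corollary}

The first half of the argument also gives a result for individual triples.

\begin{theorem}[= Theorem~\ref{thm:parity}]\label{thm:parityintro}
Let $(A,B,C)$ be admissible, and assume that $C$ has a prime factor other than $r$. Let $q\nmid rAB$ be a prime. For $p$ large enough, \eqref{eq:GFE} has no primitive solution with $q\mid xy$.
\end{theorem}

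In particular, for large $p$ the condition $10\mid xy$ in Azon's theorem can be weakened to $2\mid xy$.

These results fall short of the prediction of the $abc$ conjecture, since we bound the set of exceptional triples without determining it. We also give no explicit lower bound for $p$, so the numerical bound $p>71$ is not recovered. Finally, Theorem~\ref{thm:intro}(1) leaves out the case $AB=\pm r^a$. For $a=0$ the statement is false, because of the solutions with $z=0$.

\subsubsection*{The modular method and Darmon's program}

Darmon \cite{Da} attaches to a solution of \eqref{eq:GFE} two Jacobians $J^\pm$ with real multiplication by $\K=\Q(\zeta_r)^+$. The computations of \cite{Az} use $J^-$. We use $J^+$, whose modularity was recently proved by Mocanu, Pacetti and Villagra Torcomian \cite{MPV}. If there are solutions for infinitely many $p$, level lowering produces one Hilbert newform $g$ that shares the local properties of these Jacobians. In particular, $g$ has coefficients in $\K$ and is Eisenstein at the prime $\fr$ above $r$.

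This passage from characteristic $p$ to characteristic $r$ goes back to \cite{Da}, and is developed in \cite{BCDF1} and, for the signature $(r,r,p)$, in \cite{BCDF3}. Those papers obtain a contradiction modulo $\fr$, using the fact that $g$ has very small level. For typical coefficients the level has many prime factors, and we work modulo a growing power of $\fr$ instead.

\subsubsection*{Our contribution}

The new ingredient is Theorem~\ref{thm:count}. It says that, for almost all coefficients, no $\fr$-adic representation has the properties forced on $\rho_{g,\fr}$. Write $L=\log\log X$. Over $\Q(\zeta_r)$, such a representation has pro-$r$ image, so it is determined by its values on $O(L)$ generators. Modulo $\fr^{O(\log L)}$ there are $\exp(O(L\log L))$ choices for these values. We fix one choice and move $O(\log L)$ prime factors of the coefficients. We show that the traces of Frobenius at $L^2$ small primes are then well spread out, so that they are all congruent to small integers of $\K$ with probability at most about $(2/r)^{L^2}$. This outweighs the number of choices.

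Several ideas are borrowed. Moving primes through product sets, and taking alternating sums over cubes to reach a cocycle controlled by the Chebotarev theorem, is the basis of Smith's work on Selmer groups \cite{Sm1,Sm2}. The description of nilpotent extensions by their values on inertia generators is used by Koymans and Pagano \cite{KP}. The duality we need is the Poisson formula of Alberts and O'Dorney \cite{AO}. Our additions are a formula for alternating sums of traces (Lemma~\ref{lem:cube}) and the use of random lifts to a free pro-$r$ group, which lets us apply the Cauchy--Schwarz inequality on a whole product set.

\section{Background and notation}

\subsection{Notation}

Let $\zeta$ be a primitive $r$-th root of unity, $F=\Q(\zeta)$ and $\K=\Q(\zeta+\zeta^{-1})$. Let $\fr$ be the prime of $\K$ above $r$, with completion $\K_\fr$, valuation ring $\Oo_\fr$ and normalised valuation $v_\fr$. Put $\Oo=\Z_r[\zeta]$ and $\varpi=\zeta-\zeta^{-1}$. A bar denotes conjugation in $\Q_r(\zeta)/\K_\fr$. Thus $\bar\varpi=-\varpi$, and $\varpi^2$ generates $\fr\Oo_\fr$. We identify $\mu_r$ with $\Ff_r$ through $\zeta$, and write $\ee(a)=\exp(2\pi i a/r)$ for $a\in\Ff_r$.

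Let $v\nmid r$ be a finite place of $F$. Its norm satisfies $Nv\equiv1\bmod r$. We fix a decomposition group at $v$, with inertia group $I_v$, and an arithmetic Frobenius lift $\Fr_v$. We also fix $\sigma_v\in I_v$ that multiplies the $r$-th root of a uniformiser by $\zeta$. In any pro-$r$ quotient of $G_F$, the element $\sigma_v$ generates the image of $I_v$.

Finally, we fix a finite set $\Sigma$ of such places whose Frobenius elements generate the Galois group of the maximal abelian extension of $F$ of exponent $r$ unramified outside $r$.

\subsection{Duality and sums over primes}

We will use three known results. The first is Poisson summation for Poitou--Tate duality, with the constant given by the Greenberg--Wiles formula \cite[\S2]{AO}.

\begin{theorem}\label{thm:poisson}
Let $\Lambda$ be a finite $\Ff_r[G_F]$-module, $\Lambda^*=\operatorname{Hom}(\Lambda,\mu_r)$, and let $\langle\ ,\ \rangle_v$ be the local Tate pairing with values in $\Ff_r$. For each place $v$, let $\Phi_v$ be a complex function on $H^1(F_v,\Lambda)$, equal to the indicator function of the unramified classes for all but finitely many $v$. Put
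\[
\widehat\Phi_v(z^*)=\frac1{|H^0(F_v,\Lambda)|}\sum_{z\in H^1(F_v,\Lambda)}\Phi_v(z)\,\ee(\langle z,z^*\rangle_v).
\]
Then
\[
\frac{1}{|H^0(F,\Lambda)|}\sum_{z\in H^1(F,\Lambda)}\prod_v\Phi_v(z)=\frac{1}{|H^0(F,\Lambda^*)|}\sum_{z^*\in H^1(F,\Lambda^*)}\prod_v\widehat\Phi_v(z^*).
\]
\end{theorem}

If $v\nmid r$ and $\Lambda$ is unramified at $v$, the two groups of unramified classes are exact annihilators of each other. If the decomposition group acts trivially and one of $z,z^*$ is unramified, then
\begin{equation}\label{eq:tame}
\langle z,z^*\rangle_v=z(\sigma_v)\cdot z^*(\Fr_v)-z(\Fr_v)\cdot z^*(\sigma_v),
\end{equation}
with a sign convention that does not depend on $v$.

The second result follows from the effective Chebotarev theorem \cite[Theorem 9.2]{LO}. An exceptional zero belongs to a real character, so it does not contribute.

\begin{theorem}\label{thm:LO}
Let $F'$ be a number field and $\chi$ a character of $G_{F'}$ of finite order with $\chi^2\neq1$. Let $n'$ and $\Delta'$ be the absolute degree and discriminant of the field cut out by $\chi$. If $\log x\geq10n'(\log|\Delta'|)^2$, then
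\[
\sum_{N\mathfrak l\le x}\chi(\Fr_{\mathfrak l})\ll n'x\exp\bigl(-c_0\sqrt{(\log x)/n'}\bigr),
\]
where $\mathfrak l$ runs over the primes of $F'$ at which $\chi$ is unramified, and $c_0>0$ and the implied constant are absolute.
\end{theorem}

The third is the standard upper bound for multiplicative functions \cite[Theorem 01]{HT}. If $\mathcal P$ is a set of primes $\le x$, and $\omega_{\mathcal P}(a)$ is the number of its elements that divide $a$, then, with $0^0=1$,
\begin{equation}\label{eq:sieve}
\sum_{a\le x}t^{\omega_{\mathcal P}(a)}\ll x\exp\Bigl(-(1-t)\sum_{\ell\in\mathcal P}\frac1\ell\Bigr)\qquad(0\le t\le1).
\end{equation}

\section{The Frey curve and its reduction types}

Let $f_r$ be the polynomial with $f_r(w+w^{-1})=w^r+w^{-r}$. For $s\in\Q\setminus\{0,1\}$, let $J(s)/\K$ be the Jacobian of Darmon's curve
\[
C_r^+(s):\quad V^2=(U+2)\bigl(f_r(U)+2-4s\bigr).
\]
It has real multiplication by $\Oo_\K$ \cite{TTV}. It gives a strictly compatible system $\rho_{J(s),\lambda}:G_\K\to\GL_2(\K_\lambda)$ with cyclotomic determinant \cite{Da,BCDF2,Az}.

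The following facts are essentially known \cite{Da,Az,GP}. We include a proof that treats even and odd places together.

\begin{proposition}\label{prop:local}
Let $J=J(s)$, and let $v\nmid r$ be a finite place of $F$.
\begin{enumerate}
\item The group $\rho_{J,\fr}(G_F)$ is pro-$r$.
\item If $e=v(s(s-1))>0$, then $J$ has split toric reduction over $F_v$. If moreover a prime $p>r$ divides $e$, then $J[p]$ extends to a finite flat group scheme over the integers of $F_v$.
\item Otherwise $J$ has potential good reduction at $v$. The group $I_v$ acts on the Tate modules prime to $v$ trivially if $r\mid v(s)$, and through a group of order $r$ if not.
\end{enumerate}
\end{proposition}

\begin{proof}
The curve $\mathcal D:w^r=t(t-1)/(t-s)$ has genus $r-1$. It is a double cover of $C_r^+(s)$, through
\[
U=w+w^{-1},\qquad V=(w+1)(w^r+1-2t)\,w^{-(r+1)/2}.
\]
Over $F$, the automorphism $w\mapsto\zeta w$ makes $\Jac\mathcal D$ a $\Z[\zeta]$-module, on which the covering involution acts semilinearly. Hence $(a,b)\mapsto a+(\zeta-\zeta^{-1})b$ is an isogeny $J^2\to\Jac\mathcal D$ over $F$, of degree dividing a power of $2r$. It suffices to study $\Jac\mathcal D$.

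(1) The $(1-\zeta)$-torsion is generated by differences of the four ramification points of $t:\mathcal D\to\mathbb P^1$, which are rational. So $G_F$ acts trivially on the $r$-adic Tate module modulo $1-\zeta$.

(2) By the symmetry $(s,t,w)\mapsto(1-s,1-t,-w)$ we may assume $v(s)=e$. On the annulus $0<v(t)<e$, the function $t(t-1)/(t-s)=(t-1)/(1-s/t)$ is an $r$-th power. The stable reduction therefore consists of the two rational curves $w^r=t-1$ and $w^r=t'/(1-t')$, where $t'=t/s$, meeting in $r$ rational nodes of thickness $e$. So the reduction is split toric, and the monodromy pairing is divisible by $e$ \cite[Expos\'e IX]{SGA7}. If $p\mid e$, every period of the uniformisation by a split torus is a unit times a $p$-th power. The $p$-torsion is then an extension of $(\Z/p\Z)^{r-1}$ by $\mu_p^{r-1}$ given by Kummer classes of units, so it is finite flat.

(3) If $v(s)=v(s-1)=0$, the branch points stay distinct modulo $v$ and $\mathcal D$ has good reduction. If $v(s)<0$, use the coordinates $(t,s^{1/r}w)$ and $(t/s,s^{-1/r}w)$ over $F_v(s^{1/r})$. They give the components $w^r=t(1-t)$ and $w^r=t^2/(t-1)$, each of genus $(r-1)/2$. So $\Jac\mathcal D$ has good reduction over this field. Its inertia group over $F_v$ acts on each component by scaling $w$, and hence acts faithfully on the reduced Jacobian.
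\end{proof}

We also need modularity. By \cite[Appendix A]{GP}, the curve $C_r^+(s)$ realises the hypergeometric motive with parameters $(\frac1r,-\frac1r),(0,0)$ at the point $1/s$. Hence \cite[Theorem A(1)]{MPV} gives the following.

\begin{theorem}[Mocanu--Pacetti--Villagra Torcomian]\label{thm:mod}
If $s\notin\{2^{\pm1},4^{\pm1},(4/3)^{\pm1}\}$, then $J(s)/\K$ is modular.
\end{theorem}

\section{Properties of the $2$-dimensional representations}

In this section we pass from an infinite sequence of solutions to a single $\fr$-adic representation. Throughout, $(A,B,C)$ is admissible and $C$ has a prime factor other than $r$.

Let $(x,y,z)$ be a primitive solution to \eqref{eq:GFE}. The three terms of the equation are pairwise coprime. Indeed, a common prime factor would fail to divide one of the variables. The corresponding term would have valuation $<r$, while the other two would have valuation $\geq r$.

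We call the solution \emph{large} if some term exceeds $4$ in absolute value. Then $xyz\ne0$, and we put
\[
s_0=\frac{Ax^p}{Cz^r},\qquad\text{so that}\qquad s_0(s_0-1)=-\frac{AB(xy)^p}{(Cz^r)^2}.
\]
The variety $J=J(s_0)$ is modular by Theorem~\ref{thm:mod}. For each $p$ fix a prime $\mathfrak P\mid p$ of $\overline\Q$. Let $\fp$ be the prime of $\K$ below it, and let $\rhobar=\rhobar_{J,\fp}\otimes\overline\Ff_p$. Since $F/\K$ is unramified at the finite places other than $\fr$, Proposition~\ref{prop:local} shows that, for $p\nmid ABC$, the representation $\rhobar$ is unramified outside $prABC$ and finite above $p$.

\subsection{Absolute irreducibility}

The argument for the next lemma is standard; compare \cite{BCDF1}.

\begin{lemma}\label{lem:irr}
If $p$ is large in terms of $r,A,B,C$, the restriction of $\rhobar$ to $G_{\K(\zeta_p)}$ is irreducible.
\end{lemma}

\begin{proof}
By Raynaud's theorem \cite{Ra}, each character of inertia above $p$ that occurs in $\rhobar$ is a product of distinct fundamental characters.

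Suppose that $\rhobar^{\rm ss}=\theta\oplus\theta'$. There is an even integer $N$, depending only on $r$, such that $\theta^N$ and $\theta'^N$ are unramified outside $p$. Class field theory gives exponents $a_\tau\in\{0,1\}$, for $\tau\in\Gal(\K/\Q)$, that describe $\theta$ on inertia above $p$ and satisfy $\prod_\tau\tau(u)^{Na_\tau}\equiv1\bmod\fp$ for all $u\in\Oo_\K^\times$. If the $a_\tau$ are not all equal, Dirichlet's theorem provides a unit for which this product is not $1$, and $p$ is bounded. Otherwise, exchanging $\theta$ and $\theta'$ if necessary, $\theta^N$ is everywhere unramified. Then $\theta^{Nh}=1$, where $h$ is the class number of $\K$. At a place dividing $C$ and not $r$, the variety $J$ has potential good reduction. So an eigenvalue $\mu$ of a Frobenius lift satisfies $\mu^{Nh}\equiv1\bmod\mathfrak P$. As $\mu$ lies in a finite set of Weil numbers of weight one, $p$ is again bounded.

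Thus $\rhobar$ is irreducible. If it became reducible over $\K(\zeta_p)$, it would be induced from the quadratic subextension, which is ramified above $p$. The ratio of the two characters of inertia would then have order $2$. But this ratio is the power of a fundamental character of some level $f$ with exponent $b=\sum_{i<f}\pm p^i$, and $0<2|b|<p^f-1$.
\end{proof}

\subsection{Level lowering}

\begin{proposition}\label{prop:limit}
Suppose given a large primitive solution, with Jacobian $J_p$, for each $p$ in an infinite set of primes. After passing to an infinite subset, there is a Hilbert newform $g$ over $\K$, of parallel weight $2$, trivial character and level dividing a power of $rABC$, with the following property. Let $h$ be an element of a decomposition group of $G_\K$ at a finite place not dividing $r$, lifting a non-negative power of Frobenius. Then
\[
\tr\rho_g(h)=\tr\rho_{J_p}(h)\qquad\text{for all but finitely many }p.
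\]
\end{proposition}

Here the traces are algebraic integers, computed in any member of the compatible system whose residue characteristic is prime to the place.

\begin{proof}
We use level lowering in the following form; see \cite[Th\'eor\`eme 3.2.2]{BD}, as applied in \cite[\S8]{BCDF2}. Suppose that $p\geq7$ is unramified in $\K$, that $J$ is modular, and that $\rhobar$ is finite above $p$ and irreducible on $G_{\K(\zeta_p)}$. Then $\rhobar\simeq\rhobar_{g,\mathfrak P}$ for a newform $g$ of parallel weight $2$ and trivial character, whose level divides the conductor of $J$ and is prime to $p$ and to the places where $\rhobar$ is unramified.

By Lemma~\ref{lem:irr} this applies for large $p$. The conductor exponents of $J_p$ at the places dividing $rABC$ are bounded \cite{BK}. So there are finitely many possible $g$, and one of them occurs for infinitely many $p$. For fixed $h$, the numbers $\tr\rho_{J_p}(h)\in\Oo_\K$ have bounded conjugates, so they lie in a finite set. They are congruent to $\tr\rho_g(h)$ modulo $\mathfrak P$, hence equal to it for large $p$.
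\end{proof}

\begin{theorem}\label{thm:parity}
Let $q\nmid rAB$ be a prime. For $p$ large enough, \eqref{eq:GFE} has no primitive solution with $q\mid xy$.
\end{theorem}

\begin{proof}
By coprimality of the terms, such a solution has $xy\neq0$ and $q\nmid C$. In particular it is large. If there were one for infinitely many $p$, the form $g$ of Proposition~\ref{prop:limit} would have level prime to $q$. By Proposition~\ref{prop:local}(2), $\rho_g(\Fr_v)$ would have eigenvalues $1$ and $Nv$ at a place $v\mid q$ of $F$. This contradicts the Ramanujan bound \cite{Bl}.
\end{proof}

\subsection{The $\fr$-adic representation}

\begin{definition}\label{def:type}
Let $N,C$ be non-zero integers and $\nu\geq1$. A continuous representation $\rho:G_F\to\GL_2(\K_\fr)$ has \emph{type $(N,C,\nu)$} if the following hold.
\begin{enumerate}
\item[(T1)] It has pro-$r$ image and is unramified outside $rNC$.
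\item[(T2)] For every $v\mid C$ with $v\nmid r$, the element $\rho(\sigma_v)$ has order $r$.
\item[(T3)] For every $v\nmid rNC$, the trace of $\rho(\Fr_v)$ lies in $\Oo_\K$, and its conjugates have absolute value at most $Nv+1$.
\item[(T4)] For some $h\in G_F$, the valuation $v_\fr\bigl((\tr\rho(h))^2-4\det\rho(h)\bigr)$ is even and at most $\nu$.
\end{enumerate}
\end{definition}

\begin{proposition}\label{prop:type}
Let $(A,B,C)$ be exceptional with $|C|\geq r^r$, and let $q_0\neq r$ be a prime dividing $AB$. Then there is a representation of type $(AB,C,\nu)$, where $\nu=(r-1)\,v_r(q_0^{r-1}-1)$.
\end{proposition}

\begin{proof}
The integer $C$ has a prime factor other than $r$. Every primitive solution has $z\neq0$, since $AB\neq\pm1$, so it is large. Let $g$ be given by Proposition~\ref{prop:limit}. By the Chebotarev theorem, an $r$-adic representation attached to $g$ has traces in $\K_\fr$. It is irreducible, and complex conjugation has eigenvalues $1$ and $-1$, so it can be realised over $\K_\fr$. Let $\rho$ be its restriction to $G_F$.

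By Proposition~\ref{prop:local}(1), $\tr\rho\equiv2$ and $\det\rho\equiv1$ modulo $\fr$. This gives (T1). Property (T3) is inherited from the $J_p$. If $v\mid C$ and $v\nmid r$, then $v(s_0)$ is negative and prime to $r$. By Proposition~\ref{prop:local}(3), $\rho(\sigma_v)$ has eigenvalues $\zeta^{\pm a}\neq1$, which gives (T2). Finally, let $v\mid q_0$. By Proposition~\ref{prop:local}(2), a power of $\rho(\Fr_v)$ has eigenvalues $1$ and $q_0^{r-1}$. Its discriminant $(q_0^{r-1}-1)^2$ has valuation $\nu$, which gives (T4).
\end{proof}

\section{Pro-$r$ representations and their traces}

This section is purely algebraic. We first choose coordinates adapted to an element of order $r$, and then compute the alternating sum of traces over a cube of representations.

\subsection{Choice of coordinates}

Identify $\K_\fr^2$ with $\Q_r(\zeta)$. Every endomorphism has the form $[w,y]:u\mapsto wu+y\bar u$, with $w,y\in\Q_r(\zeta)$, and
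\begin{equation}\label{eq:mult}
[w,y][w',y']=[ww'+y\bar y',\ wy'+y\bar w'],\qquad\tr[w,y]=w+\bar w,\qquad\det[w,y]=w\bar w-y\bar y.
\end{equation}
For $m\geq1$, define a pro-$r$ group and a homomorphism by
\[
\Gamma_m=\{[w,y]:\ w\in1+\varpi\Oo,\ y\in\varpi^m\Oo\},\qquad\xi:\Gamma_m\to\Ff_r,\quad[w,y]\mapsto y/\varpi^m\bmod\varpi.
\]

\begin{lemma}\label{lem:orderr}
Let $\gamma=[w,y]\in\ker\xi$ have order $r$. Then $\det\gamma=1$ and $w\equiv\zeta^a\bmod\varpi^{2m+1}$ for some $a\in\Ff_r^\times$. Every element of $\Gamma_m$ that commutes with $\gamma$ lies in $\ker\xi$.
\end{lemma}

\begin{proof}
Since $\zeta\notin\K_\fr$, the eigenvalues of $\gamma$ are $\zeta^{\pm a}$ with $a\ne0$. Evaluating the characteristic polynomial at $w$ gives $(w-\zeta^a)(w-\zeta^{-a})=-y\bar y\in\varpi^{2m+2}\Oo$. The two factors differ by a uniformiser, so one of them lies in $\varpi^{2m+1}\Oo$. If $[w',y']\in\Gamma_m$ commutes with $\gamma$, then $y'(w-\bar w)=y(w'-\bar w')$. As $w-\bar w$ is a uniformiser and $\varpi$ divides $w'-\bar w'$, we get $y'\in y\Oo$.
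\end{proof}

\begin{lemma}\label{lem:coords}
Let $\Gamma\subset\GL_2(\K_\fr)$ be a pro-$r$ group containing an element whose discriminant has even valuation at most $\nu$. From any family of $r^{4\nu}n$ elements of order $r$ in $\Gamma$ one can select $n$, and choose an identification $\K_\fr^2=\Q_r(\zeta)$ and an integer $1\le m\le\nu$, so that $\Gamma\subset\Gamma_m$, $\xi(\Gamma)\neq0$, and the selected elements lie in $\ker\xi$.
\end{lemma}

\begin{proof}
Let $\gamma\in\Gamma$ have order $r$. Choose the identification so that $\gamma$ is multiplication by a root of unity. Every $\Gamma$-stable lattice is then a fractional ideal, and after rescaling $\Oo$ is stable. The image of $\Gamma$ in $\GL(\Oo/\varpi^2)=\GL_2(\Ff_r)$ is an $r$-group containing the non-trivial image of $\gamma$, so it is generated by that image. Applying $[w,y]\in\Gamma$ to $1$ and $\varpi$, we find $w\pm y\equiv1\bmod\varpi$. Hence $\Gamma\subset\Gamma_1$, and the stable lattices are exactly the $\varpi^i\Oo$.

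Two elements of $\Gamma$ have coordinates congruent modulo $\varpi^{2\nu}$ exactly when their difference maps every stable lattice $\mathcal L$ into $\fr^\nu\mathcal L$. This relation does not depend on $\gamma$, and has at most $r^{4\nu}$ classes. Select $n$ members of the family in one class, and take for $\gamma$ one of them. All the selected elements then have $y\in\varpi^{2\nu}\Oo$.

The discriminant of $[w,y]$ is $(w-\bar w)^2+4y\bar y$. The first term is zero or has odd $\fr$-adic valuation. So, by hypothesis, some element of $\Gamma$ has $v_\fr(y\bar y)\le\nu$. The largest $m$ with $\Gamma\subset\Gamma_m$ therefore satisfies $m\le\nu<2\nu$, and has the required properties.
\end{proof}

\subsection{Alternating sums over a cube}\label{sec:cube}

For $k\geq0$ put $\Lambda=\Ff_r[\epsilon_1,\dots,\epsilon_k]/(\epsilon_1^2,\dots,\epsilon_k^2)$, with the involution $\bar\epsilon_i=-\epsilon_i$. For $y\in\Lambda$, let $y(0)$ be its constant term, and $\tp(y)$ its coefficient of $\epsilon=\epsilon_1\cdots\epsilon_k$. Every non-zero ideal of $\Lambda$ contains $\epsilon$, so the pairing $\tp(yy')$ is perfect. The quadratic form $Q(y)=\tp(y\bar y)$ satisfies
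\begin{equation}\label{eq:Q}
Q(y+u\epsilon)=Q(y)+2u\,y(0)\qquad\text{for }u\in\Ff_r,\text{ if $k\geq2$ is even.}
\end{equation}

Let $\Free$ be a free pro-$r$ group on finitely many letters, which include $x_1,x_1',\dots,x_k,x_k'$. Let $\gamma_1,\dots,\gamma_k\in\ker\xi$ have order $r$, with exponents $a_i$ as in Lemma~\ref{lem:orderr}. Choose $g_x\in\Gamma_m$ for each other letter $x$. For $\omega\in\{0,1\}^k$ define $\rho_\omega:\Free\to\Gamma_m$ by
\[
x_i\mapsto\gamma_i^{1-\omega_i},\qquad x_i'\mapsto\gamma_i^{\omega_i},\qquad x\mapsto g_x.
\]
Let $\kappa_i:\Free\to\Ff_r$ send $x_i'$ to $1$, $x_i$ to $-1$, and the other letters to $0$. We let $\Free$ act on $\Lambda$ through the character
\[
\Theta=\prod_{i=1}^k(1+a_i\kappa_i\epsilon_i):\Free\to\Lambda^\times.
\]
The values of $\Theta$ span $\Lambda$, so the submodules of $\Lambda$ are its ideals.

\begin{lemma}\label{lem:cube}
There is a cocycle $c:\Free\to\Lambda$ with the following properties.
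\begin{enumerate}
\item The values $c(x_i)$ and $c(x_i')$ depend only on $\gamma_i$, and $c(x)=\xi(g_x)$ for the other letters. The constant term of $c$ is $\xi\circ\rho_\omega$, for every $\omega$.
\item If $k\geq2$ is even and $\Theta(\phi)=1$, then
\[
\sum_{\omega}(-1)^{|\omega|}\tr\rho_\omega(\phi)\equiv(-1)^m\varpi^{2m+k}\,Q(c(\phi))\pmod{\varpi^{2m+k+1}}.
\]
\end{enumerate}
\end{lemma}

\begin{proof}
Let $\Rr$ be the $\Oo$-algebra of functions $\{0,1\}^k\to\Oo$ generated by the functions $\epsilon_i=\varpi\omega_i$. It is free over $\Oo$ on the square-free monomials in the $\epsilon_i$, it is stable under conjugation, and $\epsilon_i^2=\varpi\epsilon_i$. Hence $\Rr/\varpi\Rr=\Lambda$, compatibly with the involutions.

As a function of $\omega$, we have $\rho_\omega(\phi)=[W(\phi),\varpi^mY(\phi)]$ with $W(\phi)\in\Rr^\times$ and $Y(\phi)\in\Rr$. Indeed, such pairs form a closed group by \eqref{eq:mult}, and the claim holds on the letters. For instance, if $\gamma_i=[w_i,y_i]$, then $x_i'$ maps to $[1+\omega_i(w_i-1),\omega_iy_i]$, where $\varpi\mid w_i-1$ and $\varpi^{m+1}\mid y_i$.

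By \eqref{eq:mult}, $W$ is multiplicative modulo $\varpi^{2m}\Rr$. Checking on the letters with Lemma~\ref{lem:orderr}, we obtain
\begin{equation}\label{eq:W}
W(\phi)\equiv u(\phi)\prod_i\zeta^{a_i\kappa_i(\phi)\omega_i}\pmod{\varpi^{2m}\Rr},
\end{equation}
where $u:\Free\to1+\varpi\Oo$ is a character that does not depend on $\omega$. Since $\zeta^{2a\omega_i}\equiv1+a\epsilon_i\bmod\varpi\Rr$, the image of $W/\overline W$ in $\Lambda$ is $\Theta$. Let $c$ be the image of $Y/\overline W$. Then \eqref{eq:mult} gives $c(\phi\phi')=c(\phi)+\Theta(\phi)c(\phi')$, and (1) is clear.

Now let $\Theta(\phi)=1$, so that all $\kappa_i(\phi)$ vanish. Then $c(\phi)$ is the image of $Y=Y(\phi)$. The identity $\tr g=1+\det g-\det(g-1)$ gives
\[
\tr\rho_\omega(\phi)=1+\det\rho_\omega(\phi)-(W-1)(\overline W-1)+(-1)^m\varpi^{2m}Y\overline Y.
\]
The determinant does not depend on $\omega$, since $\det\gamma_i=1$. By \eqref{eq:W}, the product $(W-1)(\overline W-1)$ is congruent to the constant $(u-1)(\bar u-1)$ modulo $\varpi^{2m+1}\Rr$. For $k$ even, the alternating sum of an element of $\Rr$ is $\varpi^k$ times its coefficient of $\epsilon_1\cdots\epsilon_k$. This proves (2).
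\end{proof}

\section{Equidistribution of traces of Frobenius}\label{sec:equi}

We now show that the representations of Definition~\ref{def:type} are rare when some of the ramified primes vary in a product set. Fix $\nu\geq1$, let $X$ be large, and put
\[
L=\log\log X,\qquad\alpha=\frac1{100\,r^{r+1}},\qquad Y_j=\exp(e^{j\alpha L}),\qquad n=2\lceil2r\log L\rceil.
\]
Implied constants may depend on $r$ and $\nu$. A quantity is \emph{negligible} if it is $O_K(\exp(-L^K))$ for every $K$. It stays negligible after multiplication by $\exp(L^{O(1)})$, or after taking a root of order $L^{O(1)}$. For $k\le n$ we have $r^k=L^{O(1)}$ and $|\Lambda|=r^{2^k}\le\exp(L^{O(1)})$.

\subsection{Boxes of primes}

\begin{definition}
A \emph{box} consists of the following.
\begin{itemize}
\item A non-zero integer $M$ with at most $7L$ distinct prime factors.
\item A set $T$ of $\lceil L^2\rceil$ places of $F$, lying above distinct primes $q\le L^3$. We require that $q\equiv1\bmod r$, that $q\nmid M$, and that no place of $\Sigma$ divides $q$.
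\item Pairwise disjoint sets $\X_1,\dots,\X_n$ of primes in $(Y_1,Y_2]$ that are inert in $F$ and do not divide $M$. Each $\X_i$ has at least $Y_1^{1/3}$ elements, and the quotient of any two of its elements is an $r$-th power in $F_v$ for all $v\in T\cup\Sigma$.
\item The set $\X_0$ of all primes not dividing $M$ that lie in a given interval $(P,2P]$, with $P\geq Y_5/2$, and in a given invertible class modulo $r$.
\end{itemize}
\end{definition}

Let $\mathcal W$ be the set of elements of $\Oo_\K$ whose conjugates have absolute value at most $L^3+1$. We have $|\mathcal W|\ll L^{3(r-1)/2}$, so $|\mathcal W|\le r^{n/2-1}$.

A point $\bl=(\ell_0,\dots,\ell_n)\in\X_0\times\dots\times\X_n$ is \emph{bad} if there are $m\le\nu$ and a continuous $\rho:G_F\to\Gamma_m$, unramified outside $rM\ell_0\cdots\ell_n$, such that:
\begin{itemize}
\item for $1\le i\le n$, the element $\rho(\sigma_{\ell_i})$ has order $r$ and lies in $\ker\xi$;
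\item the character $\xi\circ\rho$ is ramified at some place above $\ell_0$;
\item $\tr\rho(\Fr_v)\in\mathcal W$ for all $v\in T$.
\end{itemize}

\begin{proposition}\label{prop:box}
For $X$ large enough, the proportion of bad points in any box is at most $e^{-L^2/2}$.
\end{proposition}

The proof occupies the rest of this section.

\subsection{A random free presentation}

Let $S$ be the set of places of $F$ dividing $rM$ or a prime in one of $\X_0,\dots,\X_n$. Let $G$ be the Galois group of the maximal pro-$r$ extension of $F$ unramified outside $S$. Let $\Free$ be the free pro-$r$ group on letters $x_v$, for $v\in S$ with $v\nmid r$, and $\tilde x_v$, for $v\in\Sigma$. We make the following random choices.

\begin{enumerate}
\item Map $x_v$ to a conjugate of $\sigma_v$, and $\tilde x_v$ to a conjugate of $\Fr_v$. The conjugating elements are independent and Haar distributed in $G$. The resulting map $\Free\to G$ is onto, because, by the choice of $\Sigma$, no non-zero character $G\to\Ff_r$ kills its image. Let $R$ be its kernel.
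\item For each $v\in T$, choose independently a uniformly distributed lift $\phi_v\in\Free$ of $\Fr_v\in G$.
\item Independently of the above, choose $\bl$ uniformly in the box, and a place $v_0\mid\ell_0$ of $F$ uniformly.
\end{enumerate}

All primes in $\X_0$ have the same decomposition group in $\Gal(F/\Q)$, of order $f$ say. Fix representatives $\tau_j\in G_\Q$ of its cosets. The places above $\ell_0$ are then the $\tau_jv_0$.

A \emph{datum} consists of an integer $m\le\nu$ and the following elements of $\Gamma_m$: an element $g_x$ for each of the letters $x_v$ with $v\mid M$ and $\tilde x_v$ with $v\in\Sigma$; elements $\gamma_1,\dots,\gamma_n\in\ker\xi$ of order $r$; and elements $\beta_j$ such that the $b_j=\xi(\beta_j)$ are not all zero. A datum defines $\rho_{\bl}:\Free\to\Gamma_m$, depending also on $v_0$, by
\[
x\mapsto g_x,\qquad x_{\ell_i}\mapsto\gamma_i\quad(1\le i\le n),\qquad x_{\tau_jv_0}\mapsto\beta_j,
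\]
with all remaining letters sent to $1$. This homomorphism exists for every $\bl$, although it need not factor through $G$.

\subsection{Equidistribution of cocycles}

Fix a datum, an integer $0\le k\le n$, primes $\ell_i\in\X_i$ for $1\le i\le n$, and primes $\ell_i'\in\X_i\setminus\{\ell_i\}$ for $1\le i\le k$. Replacing some of the $\ell_i$ by $\ell_i'$ gives a cube of homomorphisms as in \S\ref{sec:cube}, and hence a cocycle $c:\Free\to\Lambda$.

By the definition of a box, $\kappa_i$ agrees on every letter with the Kummer character of $\ell_i'/\ell_i$. So $\Theta$ comes from a character of $G$ that does not depend on the random choices. This character is trivial on the decomposition groups at $T$. In particular $\Theta(\phi_v)=1$.

\begin{lemma}\label{lem:key}
Let $\Psi=(\Psi_v)_{v\in T}$ be a character of $\Lambda^T$ that is non-trivial on $(\Ff_r\epsilon)^T$. Then $\EE\,\Psi\bigl((c(\phi_v))_{v\in T}\bigr)$ is negligible, uniformly in the box and in the choices just fixed. The mean is over the map $\Free\to G$, the lifts $\phi_v$, and $(\ell_0,v_0)$.
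\end{lemma}

\begin{proof}
In the first three steps $v_0$ is fixed.

\medskip\noindent\textbf{Step 1: averaging over the lifts.}
Since $\Theta(R)=1$, the restriction of $c$ to $R$ is a homomorphism. Its image is a submodule, hence an ideal of $\Lambda$. If this ideal is non-zero it contains $\epsilon$, and the mean over the $\phi_v$ vanishes. Otherwise $c$ descends to $G$. In both cases the mean over the lifts equals
\[
\sum_{z}\Psi\bigl((z(\Fr_v))_{v\in T}\bigr),
\]
where $z$ runs over the cocycles $G\to\Lambda$ that take the value $c(x)$ on the image of each letter $x$. There is at most one such $z$.

\medskip\noindent\textbf{Step 2: averaging over the conjugates.}
Fix a cocycle $z:G\to\Lambda$. For $h,\sigma\in G$ we have
\[
z(h\sigma h^{-1})=\Theta(h)z(\sigma)+(1-\Theta(\sigma))z(h).
\]
For a letter $x$ that maps to a conjugate of $\sigma$, where $\sigma$ is $\sigma_v$ or $\Fr_v$, put
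\[
\Phi_x(z)=\PP\bigl(\theta z(\sigma)+(1-\Theta(\sigma))\mu=c(x)\bigr),\qquad(\mu,\theta)\text{ uniform in }\Lambda\times\Theta(G).
\]
This depends only on the class of $z$ in $H^1(F_v,\Lambda)$. We claim that $z$ occurs in the sum of Step 1 with probability $\prod_x\Phi_x(z)$. Choose $j$ with $b_j\neq0$. If $z(\sigma_{\tau_jv_0})$ is not a unit, both quantities are zero. If it is a unit, the ideal $z(\ker\Theta)$ is $\Lambda$, so $(z,\Theta):G\to\Lambda\rtimes\Theta(G)$ is onto, and the claim follows.

We now define local weights. Let $\Phi_v=1$ for $v\mid r\infty$, and $\Phi_v=\Phi_{x_v}$ for the other $v\in S$. At the remaining places, let $\Phi_v$ be the indicator function of the unramified classes. Then multiply $\Phi_v$ by $\Phi_{\tilde x_v}$ if $v\in\Sigma$, and by $\Psi_v(z(\Fr_v))$ if $v\in T$. As $\Lambda\rtimes\Theta(G)$ is an $r$-group, every cocycle of $G_F$ unramified outside $S$ factors through $G$. Each class contains $|\Lambda|/|H^0(F,\Lambda)|$ cocycles. By Theorem~\ref{thm:poisson}, the mean for fixed $v_0$ is therefore
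\begin{equation}\label{eq:dual}
\frac{|\Lambda|}{|H^0(F,\Lambda^*)|}\sum_{z^*\in H^1(F,\Lambda^*)}\prod_v\widehat\Phi_v(z^*).
\end{equation}
Using the pairing $\tp(yy')$, we identify $\Lambda^*$ with $\Lambda$, on which $G_F$ acts through $\Theta^{-1}$.

\medskip\noindent\textbf{Step 3: the dual sum.}
Let $S'$ consist of $\Sigma$, $T$, and the places dividing $r\prod_{i=1}^k\ell_i\ell_i'$. At a finite place $v\notin S'$, the character $\Theta$ is unramified and $\Phi_v(z)$ depends only on $z(\sigma_v)$. So $\widehat\Phi_v$ is supported on the unramified classes. If moreover $v\nmid M$ and $v$ is not one of the $\tau_jv_0$ with $b_j\neq0$, then both $\Phi_v$ and $\widehat\Phi_v$ are the indicator function of the unramified classes.

Hence only classes $z^*$ unramified outside $S'$ contribute to \eqref{eq:dual}. This set of classes does not depend on $v_0$. Filtering $\Lambda^*$ by trivial modules shows that it has $\exp(O(2^k|S'|))\le\exp(L^{O(1)})$ elements. For each of them, the product of the factors at $S'$, at infinity and at the places dividing $M$ is independent of $v_0$. It is at most $\exp(L^{O(1)})$, because $|\widehat\Phi_v|\le|H^1(F_v,\Lambda)|\le|\Lambda|^{O(1)}$.

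Choose $v_1\in T$ such that $\Psi_{v_1}$ is non-trivial on $\Ff_r\epsilon$. By \eqref{eq:tame}, $\widehat\Phi_{v_1}(z^*)$ vanishes unless $\Psi_{v_1}(y)=\ee(\tp(y\,z^*(\sigma_{v_1})))$ for all $y\in\Lambda$. We may therefore assume that
\begin{equation}\label{eq:unit}
z^*(\sigma_{v_1})\in\Lambda^\times.
\end{equation}

Let $V\subset G_F$ be the kernel of $\Theta$. It is normal in $G_\Q$, of index at most $r^{k+1}$. The restriction of $z^*$ to $V$ is a homomorphism. Consider $v=\tau_jv_0$ with $b_j\neq0$. Any local cocycle satisfies $\Theta(\Fr_v)z(\sigma_v)=Nv\cdot z(\sigma_v)=z(\sigma_v)$, so $\Phi_v=0$ unless $\Fr_v\in V$. Using \eqref{eq:tame} when $\Fr_v\in V$, we find $\widehat\Phi_v(z^*)=\psi_j(\Fr_v)$. Here $\psi_j$ is the class function on $G_F$ that vanishes outside $V$, and is given on $V$ by
\[
\psi_j(h)=\EE_{\theta\in\Theta(G)}\ \ee\bigl(b_j\tp(\theta z^*(h))\bigr).
\]
It remains to show, for each $z^*$ unramified outside $S'$ and satisfying \eqref{eq:unit}, that the mean over $(\ell_0,v_0)$ of $\prod_{b_j\neq0}\psi_j(\Fr_{\tau_jv_0})$ is negligible.

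\medskip\noindent\textbf{Step 4: averaging over $\ell_0$.}
For $\sigma\in G_\Q$ put
\[
\psi(\sigma)=\prod_{b_j\neq0}\psi_j(\tau_j\sigma^f\tau_j^{-1})
\]
if $\sigma$ acts on $F$ as the Frobenius of the primes in $\X_0$, and $\psi(\sigma)=0$ otherwise. Let $\psi^\natural$ be the average of $\psi$ under conjugation by $G_\Q$. The mean over $v_0\mid\ell_0$ of our product is $\psi^\natural(\Fr_{\ell_0})$.

Let $V\sigma$ be a coset on which $\psi$ is not identically zero, so that $\sigma^f\in V$. For $h\in V$ we have $(h\sigma)^f=\bigl(\prod_{i=0}^{f-1}\sigma^ih\sigma^{-i}\bigr)\sigma^f$. Hence $h\mapsto\psi(h\sigma)$ is an average of roots of unity times characters of $V$ of the form
\[
\chi(h)=\ee\Bigl(\sum_j\sum_{i=0}^{f-1}b_j\tp\bigl(\theta_j\,z^*(\tau_j\sigma^ih\sigma^{-i}\tau_j^{-1})\bigr)\Bigr),\qquad\theta_j\in\Theta(G).
\]
Each such $\chi$ is invariant under conjugation by $\sigma$.

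We claim that $\chi\neq1$. Fix $j_0$ with $b_{j_0}\neq0$, and let $I\subset V$ be the closed normal subgroup of $G_F$ generated by $I_{v_1}$. By \eqref{eq:unit}, $z^*(I)=\Lambda$. Take $h\in\tau_{j_0}^{-1}I\tau_{j_0}$. The elements $\tau_j\sigma^i$ represent each element of $\Gal(F/\Q)$ exactly once. The prime below $v_1$ splits completely in $F$, and $z^*$ is unramified at the other places above it. So only the term $(j,i)=(j_0,0)$ contributes to $\chi(h)$, and this term takes every value in $\Ff_r$. The claim follows.

The character $\chi$ has $f$ extensions $\tilde\chi$ to $H=\langle V,\sigma\rangle$. Their orders are divisible by $r$, so $\tilde\chi^2\neq1$. The function $h\sigma\mapsto\chi(h)$, extended by zero to $H$, equals $f^{-1}\sum\tilde\chi(\sigma)^{-1}\tilde\chi$. Thus $\psi^\natural$ is a linear combination of characters $\Ind_H^{G_\Q}\tilde\chi$, with coefficients whose absolute values have sum at most $r^{k+1}$.

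The value of $\Ind\tilde\chi$ at $\Fr_{\ell_0}$ is the sum of the values of $\tilde\chi$ at the degree one primes above $\ell_0$ in the fixed field of $H$. The field cut out by $\tilde\chi$ has degree at most $r^{k+2}=L^{O(1)}$. It is ramified only at the primes below $S'$, so the usual bound for the different gives $\log|\Delta'|\le L^{O(1)}e^{2\alpha L}$. Since $\log P\gg e^{5\alpha L}$, Theorem~\ref{thm:LO} applies at $P$ and $2P$. The primes of higher degree and those dividing $M$ contribute at most $L^{O(1)}\sqrt P$. As $|\X_0|\gg P/\log P$, we conclude that
\[
\EE_{\ell_0\in\X_0}\,\psi^\natural(\Fr_{\ell_0})\ll L^{O(1)}(\log P)\exp\bigl(-\sqrt{\log P}/L^{O(1)}\bigr),
\]
which is negligible.
\end{proof}

\subsection{Conclusion of the proof of Proposition~\ref{prop:box}}

Fix a datum, and consider the random vectors
\[
\mathbf y=\bigl(\xi(\rho_{\bl}(\phi_v))\bigr)_{v\in T},\qquad\mathbf t=\bigl(\tr\rho_{\bl}(\phi_v)\bmod\fr^{m+n/2+1}\bigr)_{v\in T}.
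\]
The vector $\mathbf y$ does not depend on $\ell_1,\dots,\ell_n$. Lemma~\ref{lem:key} with $k=0$ shows that $\PP(\mathbf y=\eta)-r^{-|T|}$ is negligible for every $\eta\in\Ff_r^T$.

Fix $\eta$, and let $T'\subset T$ be its support. Let $\lambda$ be a character of $(\Oo_\fr/\fr^{m+n/2+1})^{T'}$ that is non-trivial on $(\fr^{m+1})^{T'}$. We claim that
\begin{equation}\label{eq:bias}
\EE\bigl(1_{\mathbf y=\eta}\,\lambda(\mathbf t)\bigr)\text{ is negligible.}
\end{equation}
Let $k\in\{2,4,\dots,n\}$ be maximal such that $\lambda$ is non-trivial on $(\fr^{m+k/2})^{T'}$. There are $\lambda_v\in\Ff_r$, for $v\in T'$ and not all zero, such that
\[
\lambda\bigl(((-1)^m\varpi^{2m+k}u_v)_v\bigr)=\ee\Bigl(\sum_v\lambda_vu_v\Bigr)\qquad(u_v\in\Oo_\fr).
\]
Apply the Cauchy--Schwarz inequality once in each of $\ell_1,\dots,\ell_k$, and H\"older's inequality in the other variables. This gives
\[
\bigl|\EE\bigl(1_{\mathbf y=\eta}\,\lambda(\mathbf t)\bigr)\bigr|^{2^k}\le\EE\Bigl(1_{\mathbf y=\eta}\ \lambda\Bigl(\sum_{\omega\in\{0,1\}^k}(-1)^{|\omega|}\mathbf t_\omega\Bigr)\Bigr).
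\]
On the right we also average over $\ell_i'\in\X_i$ for $1\le i\le k$, and $\mathbf t_\omega$ is computed with $\ell_i'$ in place of $\ell_i$ when $\omega_i=1$. The terms with some $\ell_i'=\ell_i$ contribute at most $nY_1^{-1/3}$, which is negligible. For the other terms, Lemma~\ref{lem:cube} shows that the quantity being averaged is the value at $(c(\phi_v))_{v\in T}$ of the function
\[
\Lambda^T\to\mathbb C,\qquad(y_v)_v\mapsto1_{(y_v(0))_v=\eta}\ \ee\Bigl(\sum_{v\in T'}\lambda_vQ(y_v)\Bigr).
\]
By \eqref{eq:Q}, translation by $(u_v\epsilon)_v$ multiplies this function by $\ee(2\sum_{v\in T'}\lambda_v\eta_vu_v)$. This is a non-trivial character of $(\Ff_r\epsilon)^T$. So the Fourier expansion of the function involves only characters $\Psi$ as in Lemma~\ref{lem:key}. There are at most $\exp(L^{O(1)})$ of them, with coefficients of absolute value at most $1$. Since $2^k=L^{O(1)}$, we obtain \eqref{eq:bias}.

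By Fourier inversion, the probability that $\mathbf y=\eta$ and that $\mathbf t$ takes prescribed values on $T'$ is at most $r^{-|T|}r^{-n|T'|/2}$, up to a negligible error. We sum over $\eta$ and over the values coming from $\mathcal W^{T'}$. Up to a negligible error, the probability that all entries of $\mathbf t$ lie in the image of $\mathcal W$ is at most
\begin{equation}\label{eq:prob}
\Bigl(\frac{1+(r-1)|\mathcal W|r^{-n/2}}{r}\Bigr)^{|T|}\le\Bigl(\frac2r\Bigr)^{L^2}\le e^{-0.9L^2}.
\end{equation}

A datum consists of $O(L)$ elements of $\Gamma_m$. Modulo $\varpi^{2m+n+2}$ there are therefore $\exp(O(L\log L))$ classes of data, and we fix a representative of each. Suppose that $\bl$ is bad, and let $\rho$ be as in the definition. It factors through $G$. Whatever the other random choices are, the pullback of $\rho$ to $\Free$ is $\rho_{\bl}$ for some datum, and has trace $\tr\rho(\Fr_v)\in\mathcal W$ at $\phi_v$. So the event bounded in \eqref{eq:prob} holds for at least one of the representatives. The proportion of bad points is thus at most $\exp(O(L\log L)-0.9L^2)$, which is less than $e^{-L^2/2}$ for large $X$.\qed

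\section{Solving almost all families of signature $(p,p,r)$}

We now cover typical coefficients by boxes, and deduce the results of the introduction.

\subsection{Eliminating representations}

\begin{theorem}\label{thm:count}
Fix $N_0\neq0$, $\nu\geq1$ and $d\in\{1,3\}$. The number of tuples of positive integers $D_1,\dots,D_d\le X$ for which there is a representation of type $(N_0D_2\cdots D_d,D_1,\nu)$ is $O_{r,N_0,\nu}\bigl(X^d/(\log X)^\delta\bigr)$, where $\delta=1/(200\,r^{r+2})$.
\end{theorem}

\begin{proof}
We keep the notation of Section~\ref{sec:equi}, so that $\delta=\alpha/(2r)$, and put $D=D_1\cdots D_d$. A dyadic interval is an interval $(P,2P]$ with $P$ a power of $2$. We first show that all but $O(X^de^{-\delta L})$ tuples have the following properties.
\begin{enumerate}
\item[(a)] The integer $D$ has at most $6L$ distinct prime factors.
\item[(b)] No dyadic interval with $2P>Y_1$ contains two prime factors of $D$, counted with multiplicity.
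\item[(c)] The integer $D_1$ has at least $r^{4\nu}n$ distinct prime factors in $(Y_1,Y_2]$ that are inert in $F$.
\item[(d)] Let $E$ be the product of the primes $\le Y_5$ dividing $D$. Every non-zero character $G_F\to\Ff_r$ unramified outside $rN_0E$ is non-zero on $\Fr_v$ for some $v$ above a prime factor $\ell>Y_5$ of $D_1$.
\end{enumerate}

Write $\omega(a)$ for the number of distinct prime factors of $a$. Since $\sum_{a\le X}2^{\omega(a)}\ll X\log X$, property (a) fails for $O(X^d\,2^{-2L}e^L)$ tuples. Property (b) fails for
\[
\ll X^d\sum_{2P>Y_1}\Bigl(\sum_{P<\ell\le2P}\frac1\ell\Bigr)^2\ll\frac{X^d}{\log Y_1}=X^de^{-\alpha L}
\]
tuples. The inert primes have density at least $1/(r-1)$. By \eqref{eq:sieve} with $t=1/2$, property (c) therefore fails for $O\bigl(X^d\,2^{r^{4\nu}n}e^{-\alpha L/(2r-2)}\bigr)$ tuples. These three bounds are acceptable.

For (d) we may assume (a), so that $E\le Y_5^{6L}\le\sqrt X$. Fix $E$. There are $O(r^{r\omega(E)})$ characters to consider, and at most $3^{\omega(E)}$ ways to write $E=E_1\cdots E_d$. Each character cuts out a field of bounded degree with $\log|\Delta'|\ll Le^{5\alpha L}$. By Theorem~\ref{thm:LO} and partial summation, the degree one places $v$ with $Y_{11}<Nv\le\sqrt X$ at whose Frobenius the character is non-zero satisfy
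\[
\sum_v\frac1{Nv}=\frac{r-1}{r}(1-11\alpha)L+O(1).
\]
So the primes below these places have sum of reciprocals at least $L/(2r)$. If (d) fails for this character, none of these primes divides $D_1$. By \eqref{eq:sieve} with $t=0$, this leaves $O(X^dE^{-1}e^{-L/(2r)})$ tuples with $E_j\mid D_j$ for all $j$. Summing over $E$, the number of failures of (d) is
\[
\ll X^de^{-L/(2r)}\prod_{\ell\le Y_5}\Bigl(1+\frac{3r^r}{\ell}\Bigr)\ll X^d\exp\Bigl(-\frac L{2r}+15\alpha r^rL\Bigr)\le X^de^{-L/(4r)}.
\]

Now take a tuple satisfying (a)--(d), and a representation $\rho$ of the given type. By (c), (T2), (T4) and Lemma~\ref{lem:coords}, we may assume that $\rho$ takes values in $\Gamma_m$ with $m\le\nu$, that $\xi\circ\rho\neq0$, and that $\rho(\sigma_{\ell_i})\in\ker\xi$ for $n$ distinct inert prime factors $\ell_1,\dots,\ell_n\in(Y_1,Y_2]$ of $D_1$.

The character $\xi\circ\rho$ is ramified above some prime $\ell_0>Y_5$. Otherwise (d) would give a place $v\mid D_1$, with $v\nmid r$, such that $\xi(\rho(\sigma_v))=0$ and $\xi(\rho(\Fr_v))\neq0$. But $\rho(\sigma_v)$ has order $r$ and $Nv\equiv1\bmod r$, so $\rho(\Fr_v)$ commutes with it. This contradicts Lemma~\ref{lem:orderr}. For large $X$, the prime $\ell_0$ divides some $D_j$. By (b), the primes $\ell_0,\dots,\ell_n$ lie in distinct dyadic intervals $(P_i,2P_i]$, and do not divide $M=N_0D/(\ell_0\cdots\ell_n)$. By (a), $M$ has at most $7L$ distinct prime factors.

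To count these tuples, fix $j$, the $P_i$, and the integers that remain when $\ell_0,\dots,\ell_n$ are removed from $D_1,\dots,D_d$. There are at most $X^d/(P_0\cdots P_n)$ choices for these cofactors. They determine $M$, and we choose a suitable set $T$ in terms of $M$.

For $i\geq1$, split the inert primes of $(P_i,2P_i]\cap(Y_1,Y_2]$ not dividing $M$ according to their $r$-th power residue symbols at $T\cup\Sigma$. There are at most $\exp(O(L^2))$ classes. So the number of primes lying in classes with fewer than $Y_1^{1/3}$ elements is a negligible multiple of $P_i/\log P_i$. Split the primes of $(P_0,2P_0]$ not dividing $M$ according to their residue modulo $r$. The products of the remaining classes are boxes, and by (T3) our tuple $(\ell_0,\dots,\ell_n)$ is bad whenever it lies in one. By Proposition~\ref{prop:box}, the number of possibilities for $(\ell_0,\dots,\ell_n)$ is at most
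\[
2e^{-L^2/2}\prod_{i=0}^n\frac{c_1P_i}{\log P_i},
\]
with $c_1$ an absolute constant. The sum of $1/\log P$ over the powers of two in $[2,X]$ is $O(L)$. The total is therefore at most $X^de^{-L^2/2}L^{O(n)}$, which is $O(X^de^{-\delta L})$.
\end{proof}

\subsection{Diophantine consequences}

\begin{theorem}\label{thm:main}
Let $\delta=1/(200\,r^{r+2})$. If $AB$ has a prime factor other than $r$, then $(A,B,C)$ is exceptional for $O_{r,A,B}(X/(\log X)^\delta)$ values of $C$ with $|C|\le X$. Moreover, there are $O_r(X^3/(\log X)^\delta)$ exceptional triples with $|A|,|B|,|C|\le X$.
\end{theorem}

\begin{proof}
We may assume $|C|\geq r^r$. The first statement follows from Proposition~\ref{prop:type} and from Theorem~\ref{thm:count} with $d=1$ and $N_0=AB$.

For the second, the primes $q_0\neq r$ with $q_0^{r-1}\not\equiv1\bmod r^2$ form a union of residue classes of density $1-1/r$. By \eqref{eq:sieve}, all but $O(X/(\log X)^{1-1/r})$ values of $A$ have such a prime factor. For these, Proposition~\ref{prop:type} gives a representation of type $(AB,C,r-1)$. Apply Theorem~\ref{thm:count} with $d=3$, $N_0=1$ and $(D_1,D_2,D_3)=(|C|,|A|,|B|)$.
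\end{proof}

\begin{corollary}\label{cor:main}
If the admissible triple $(A,B,C)$ is not exceptional, then $Ax^n+By^n=Cz^r$ has only finitely many solutions $(x,y,z,n)$ with $n\geq3$ and $\gcd(x,y,z)=1$. This applies to a set of admissible triples of relative density one.
\end{corollary}

\begin{proof}
The prime factors of $n$ are bounded. So $n$ is divisible by some $n_0$ in a finite set consisting of $4$ and of odd primes. Since $2/n_0+1/r<1$, the theorem of Darmon and Granville \cite[Theorem 2]{DG} leaves finitely many primitive solutions $(x^{n/n_0},y^{n/n_0},z)$ in signature $(n_0,n_0,r)$. This bounds $x$, $y$ and $z$, and it bounds $n$ unless $x,y\in\{0,\pm1\}$. In that case $(x^n,y^n,z)$ would be a primitive solution to \eqref{eq:GFE} for every odd $p$, which is excluded. The last assertion follows from Theorem~\ref{thm:main}.
\end{proof}

\end{document}
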